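\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\into}{\hookrightarrow}

\begin{document}

\title{Homotopically finite coverings of projective varieties}
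\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note is about the two questions on coverings that led Fern\'andez de Bobadilla and Koll\'ar to study homotopy fiber bundles. We work over $\C$ and begin with the terminology.

\begin{defn}\label{main.defn}
A space is {\it homotopically finite} if it has the homotopy type of a finite CW complex. A variety $Y$ is {\it aspherical} if its universal cover $\tilde Y$ is contractible. We write $\Gamma:=\pi_1(Y)$, and $\tilde Z:=Z\times_Y\tilde Y$ for any $Z\to Y$.

A proper morphism $f:X\to Y$ with fibers $X_y$ is a {\it homotopy fiber bundle} if $Y$ is covered by open sets $U$ such that $X_y\into f^{-1}(U)$ is a homotopy equivalence for all $y\in U$. It is a {\it $\Z$-homology fiber bundle} if the sheaves $R^if_*\Z$ are locally constant, and similarly for $\Q$.

A map is {\it acyclic} if it induces an isomorphism on cohomology for every local system on the target. An acyclic map of connected CW complexes is surjective on $\pi_1$ with perfect kernel, and it is a homotopy equivalence iff this kernel is trivial \cite{HH}.
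\end{defn}

\begin{ques}[{\cite[4.1--2]{FK}}]\label{main.ques}{\ }
\begin{enumerate}
\item Which projective varieties have a homotopically finite universal cover?
\item Let $X$ be smooth and projective and $f:X\to Y$ a surjection onto an aspherical variety. If $\tilde X$ is homotopically finite, is $f$ a homotopy fiber bundle?
\end{enumerate}
\end{ques}

The versions of (\ref{main.ques}.2) for $\Q$- and $\Z$-homology fiber bundles are called the rational and the integral Bobadilla--Koll\'ar questions in \cite{LMW}. We settle the rational one in full.

\begin{thm}\label{rat.thm}
Let $f:X\to Y$ be a surjective morphism of projective varieties with $X$ smooth and $Y$ aspherical. Then $H^*(\tilde X,\Q)$ is finite dimensional iff $f$ is a $\Q$-homology fiber bundle.
\end{thm}

For a large class of bases, including all compact locally symmetric varieties, we can allow arbitrary coefficients.

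\begin{thm}\label{int.thm}
Let $Y$ be a smooth aspherical projective variety such that either
\begin{enumerate}
\item $Y$ has a K\"ahler metric of nonpositive sectional curvature, or
\item $\pi_1(Y)$ is a discrete subgroup of some $\GL_N(\C)$ with reductive Zariski closure.
\end{enumerate}
Let $X$ be any projective variety and $f:X\to Y$ a morphism with $\tilde X$ homotopically finite. Then $X_y\into\tilde X$ is acyclic for every $y\in\tilde Y$. In particular $f$ is a $\Z$-homology fiber bundle. It is a homotopy fiber bundle if the fundamental groups of the fibers have no nontrivial perfect normal subgroups.
\end{thm}

For the groups in (\ref{int.thm}.2) we also answer (\ref{main.ques}.1). By Selberg's lemma, torsion can be removed by a finite \'etale cover.

\begin{thm}\label{str.thm}
Let $X$ be a smooth projective variety such that $\pi_1(X)$ is a torsion free, discrete subgroup of some $\GL_N(\C)$ with reductive Zariski closure. The following are equivalent.
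\begin{enumerate}
\item The universal cover of $X$ is homotopically finite.
\item There is a smooth aspherical projective variety $Y$ and a $\Z$-homology fiber bundle $f:X\to Y$ inducing an isomorphism on $\pi_1$.
\end{enumerate}
\end{thm}

The perfect groups in Theorem \ref{int.thm} do occur. Thus (\ref{main.ques}.2), as originally stated, has a negative answer, and homology cannot be replaced by homotopy in Theorem \ref{str.thm}.

\begin{thm}\label{ex.thm}
There is a smooth projective fourfold $X$ and a morphism $f:X\to Y$ to a smooth curve of genus $\geq 2$, inducing an isomorphism on $\pi_1$, such that
\begin{enumerate}
\item $\tilde X$ is homotopically finite,
\item some fibers of $f$ are simply connected, and
\item the fundamental group of a general fiber maps onto the alternating group $A_5$.
\end{enumerate}
\end{thm}

We do not settle the integral question for arbitrary aspherical bases, nor (\ref{main.ques}.1) for arbitrary groups.

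\begin{say}[Earlier work]
Koll\'ar and Pardon \cite{KP} treated generically finite morphisms. Liu, Maxim and Wang \cite{LMW} proved Theorem \ref{rat.thm} when $Y$ is an abelian variety or is smooth with ample cotangent bundle, and answered the integral question for abelian varieties. The reduction to a non-vanishing statement in (\ref{red.say}) is a variant of theirs. The conjecture of \cite{FK} that homology or homotopy fiber bundles with smooth total space are smooth was disproved in \cite{CK,SW,CKSW}. Theorem \ref{ex.thm} uses the idea of \cite{CK} to hide cusps by twisting them along an abelian variety.

Theorems \ref{int.thm} and \ref{str.thm} follow from a Lefschetz theorem for the diagonal, Proposition \ref{lef.prop}, proved by Morse theory in the manner of \cite{AF,Ham}. Theorem \ref{rat.thm} follows from a non-vanishing theorem for variations of Hodge structure, Proposition \ref{vhs.prop}. There we use Gromov's real powers of a line bundle \cite{Gro}; see \cite{Eys22} for Eyssidieux's extensions of Gromov's theory. The idea of producing very singular metrics on infinite covers is taken from \cite{Kol,Tak}.
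\end{say}

\begin{say}[The basic reduction]\label{red.say}
For a projective variety $Y$ set
$$
W:=(\tilde Y\times\tilde Y)/\Gamma .
$$
The projections $p_1,p_2:W\to Y$ are fiber bundles with fiber $\tilde Y$. The diagonal $\Delta\cong Y$ is a section of both.

Coefficients are in $\Z$ or in a field, and tensor products of complexes are derived. A bounded complex $C$ on $Y$ is {\it weakly constructible} if its cohomology sheaves are locally constant on the strata of an algebraic stratification. It is {\it constructible} if, in addition, the stalks are finitely generated. Restriction to $\Delta$ gives a map
$$
C^\sharp:=Rp_{2*}p_1^*C\longrightarrow C .
$$
Its pull-back to $\tilde Y$ is the evaluation map from the constant complex $R\Gamma(\tilde Y,C)$. If $Y$ is aspherical, then its cone has no cohomology on $\tilde Y$. Our task is to show that the cone is zero.
\end{say}

\subsection*{Pluriminimal maps}{\ }

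Recall that a smooth map $u$ from a K\"ahler manifold is {\it pluriharmonic} if $\nabla du(Jv,Jv)=-\nabla du(v,v)$ for all tangent vectors $v$. This does not depend on the K\"ahler metric.

\begin{defn}\label{pm.defn}
Let $Y$ be a projective variety. Let $\Gamma$ act properly and isometrically on a complete, simply connected Riemannian manifold $\mathbf M$ of nonpositive curvature. A continuous equivariant map $u:\tilde Y\to\mathbf M$ is {\it pluriminimal} if every closed subvariety $B\subset Y$ is the image of a generically finite morphism $Z\to B$, with $Z$ smooth and projective, such that
\begin{enumerate}
\item the induced map $u_Z:\tilde Z\to\mathbf M$ is smooth and pluriharmonic, and
\item the pull-back of the metric of $\mathbf M$ is a K\"ahler metric on a dense Zariski open subset of $Z$.
\end{enumerate}
Note that $u$ is proper, since $Y$ is compact.
\end{defn}

In case (\ref{int.thm}.1) the identity of $\tilde Y$ is pluriminimal. Case (\ref{int.thm}.2) is covered by the next lemma with $X=Y$.

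\begin{lem}\label{pm.lem}
Let $f:X\to Y$ be a surjection of projective varieties with connected fibers, inducing an isomorphism on $\pi_1$. Assume that $X$ is smooth, that $\Gamma\subset\GL_N(\C)$ is discrete with reductive Zariski closure, and that $\tilde Y$ has no compact analytic subsets of positive dimension. Then $Y$ has a pluriminimal map.
\end{lem}

\begin{proof}
By \cite{Cor,Sim}, the semisimple local system on $X$ given by $\Gamma\subset\GL_N(\C)$ has a pluriharmonic metric, with Higgs bundle $(E,\theta)$. The same metric is pluriharmonic for $(E,i\theta)$, which defines a second representation of $\Gamma$. Together they give an equivariant pluriharmonic map
$$
u:\tilde X\to\mathbf M:=\bigl(\GL_N(\C)/U(N)\bigr)^2 .
$$
The action is proper since it is so on the first factor. Up to a constant factor,
$$
|du(v)|^2=|\theta(v)+\theta(v)^*|^2+|i\theta(v)-i\theta(v)^*|^2=4|\theta(v)|^2 .
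$$
This form is Hermitian, and the associated $(1,1)$-form $i\operatorname{tr}(\theta\wedge\theta^*)$ is closed. For each $o\in\mathbf M$ the function $\operatorname{dist}(u,o)^2$ is plurisubharmonic. So $u$ is constant on the fibers of $\tilde X\to\tilde Y$ and descends to $\tilde Y$.

Given $B$, let $Z$ be a resolution of a subvariety of $X$ that is generically finite and surjective over $B$. It remains to see that $\theta:T_Z\to\operatorname{End}E$ is injective somewhere. If not, the maximal rank $r$ of $du_Z$ is less than $2\dim Z$. By Sard's theorem, the locus of rank $<r$ has image of zero $r$-dimensional measure. So there is a point at which $Z\to Y$ is locally injective and such that $du_Z$ has rank $r$ along the whole fiber of $u_Z$ through it. This fiber is a compact manifold of positive dimension with complex tangent spaces $\ker\theta$. Its image in $\tilde Y$ contradicts the assumption.
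\end{proof}

\begin{say}[Good strata]\label{good.say}
Fix a pluriminimal map $u$. A smooth, locally closed subvariety $S\subset Y$ is {\it good} if $u|_{\tilde S}$ is a pluriharmonic isometric immersion for a K\"ahler metric $\omega_S$ on $S$, and there is a smooth function $\psi_S\leq 0$ on $S$ such that
$$
\ddb\psi_S\geq-\omega_S\quad\mbox{and}\quad\psi_S\to-\infty\ \mbox{ along }\ \bar S\setminus S .
$$
Every sufficiently small Zariski open subset $S$ of a closed subvariety $B$ is good. Indeed, take $Z\to B$ as in Definition \ref{pm.defn}. The induced form $\omega_Z$ is closed, semipositive and has positive volume. By \cite[Thm.0.5]{DP} there is a function $\psi$, smooth on a Zariski open set and bounded above, such that $\omega_Z+\ddb\psi$ dominates a K\"ahler form. Suppose that over $S$ the map $Z\to B$ is \'etale, $\omega_Z$ is K\"ahler and $\psi$ is smooth. Let $g_j$ be sections of an ample line bundle that cut out the preimage of $B\setminus S$. To get $\psi_S$, add to $\psi$ a small multiple of $\log\sum|g_j|^2$, average over the fibers, and subtract a constant.

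By Noetherian induction, every stratification of $Y$ is refined by a {\it good stratification}, that is, a filtration by closed subsets whose successive differences are good.
\end{say}

\subsection*{A Lefschetz theorem for the diagonal}{\ }

The index estimate comes from the following piece of linear algebra.

\begin{lem}\label{lin.lem}
Given $s,t$, there is a $c>0$ with the following property. Let $\alpha,\beta$ be $\R$-linear isometric embeddings of $\C^s,\C^t$ into a Euclidean space, and let $q_1,q_2$ be complex quadratic forms on $\C^s,\C^t$. Then on some real subspace of $\C^s\oplus\C^t$ of dimension $s+t$ we have
$$
|\alpha v-\beta w|^2+\re q_1(v)+\re q_2(w)\geq c\bigl(|v|^2+|w|^2\bigr).
$$
\end{lem}

\begin{proof}
After unitary coordinate changes in $\C^s$ and in $\C^t$ we have $q_1+q_2=\sum a_jz_j^2$ with $a_j\geq0$. Its real part is nonnegative on $E_\phi:=\bigoplus_j\R e^{i\phi_j}$ whenever all $|\phi_j|\leq\pi/4$.

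Consider the $s+t$ real planes that are the images of the coordinate axes. Any $a$ planes coming from $\alpha$ and $b$ planes coming from $\beta$ span a space of dimension at least $2\max(a,b)\geq a+b$. By Rado's theorem \cite{Rad}, one can pick one vector from each plane so that the vectors are linearly independent. Thus $(v,w)\mapsto\alpha v-\beta w$ is injective on some $E_\phi$. By analyticity, this also holds for some $\phi$ with all $|\phi_j|\leq\pi/4$. Finally, we may take the target to be $\R^{2s+2t}$. The pairs $(\alpha,\beta)$ then form a compact set, which gives a uniform $c$.
\end{proof}

\begin{prop}\label{lef.prop}
Let $Y$ have a pluriminimal map, and fix a good stratification. Let $\cF$ be a bounded complex on $W$ and $e$ an integer. Assume that, for all strata $S,T$, the sheaf $\cH^i(\cF)$ is locally constant over $S\times T$ and vanishes there if $i+\dim S+\dim T>e$. Then
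$$
H^i(W,\Delta;\cF)=0\quad\mbox{for } i>e .
$$
\end{prop}

\begin{proof}
Let $N\subset W$ be the preimage of $S\times T$. It has real dimension $2d$, where $d:=\dim S+\dim T$. Filtering $\cF$, we may assume that it is the extension by zero of a local system $\cL$ on $N$, and that $e=d$. The function
$$
\rho(x,y):=\tfrac12\operatorname{dist}\bigl(u(x),u(y)\bigr)^2
$$
is proper on $W$ and smooth on $N$. Set $W_a:=\{\rho\leq a\}$ and $\Psi:=\psi_S(x)+\psi_T(y)$.

We first estimate the Hessians for the metric $\omega_S+\omega_T$. Let $\xi,\eta$ be tangent vectors at two points of $\mathbf M$, and $P$ the parallel transport along the geodesic joining them. Let $F$ be the Jacobi field with end values $\xi,\eta$. By the second variation formula, the Hessian of $\frac12\operatorname{dist}^2$ at $(\xi,\eta)$ is at least $\int_0^1|F'|^2\geq|\xi-P\eta|^2$. The remaining terms of $\Hess\rho\,(v,w)$ are linear in $\nabla du(v,v)$ and $\nabla du(w,w)$. As $u$ is pluriharmonic, they are real parts of complex quadratic forms in $v$ and in $w$. The same holds for the Hessians of $\psi_S$ and $\psi_T$, up to their Levi forms. Hence
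$$
\Hess(\rho+\epsilon\Psi)(v,w)\geq|du(v)-P\,du(w)|^2+\re q_1(v)+\re q_2(w)-C\epsilon\bigl(|v|^2+|w|^2\bigr)
$$
with an absolute constant $C$. By Lemma \ref{lin.lem} there is an $\epsilon_0>0$ such that

\smallskip
(\ref{lef.prop}.1) for $0<\epsilon\leq\epsilon_0$, at every point of $N$, the Hessian of $\rho+\epsilon\Psi$ is $\geq c/2$ on a subspace of dimension $d$.
\smallskip

Let $0\leq a<b$, where $b$ is a regular value of $\rho|_N$. On the manifold with boundary $N_b:=N\cap W_b$ consider $h:=\rho+\epsilon\Psi$. Let $a'>a$ be a regular value of $h$ and of $h|_{\partial N_b}$. The set $N_b\cap\{h\geq a'\}$ is compact, since $\Psi\to-\infty$ along $\bar N\setminus N$. After a $C^2$-small perturbation away from the level $a'$, we may assume that $h$ is a Morse function there.

Up to homotopy, $N_b$ is obtained from $N_b\cap\{h\leq a'\}$ by attaching cells. There is one for each interior critical point, and one for each boundary point where $dh=-\lambda\,d\rho$ with $\lambda>0$. The dimension of the cell is at most the index of $\Hess(h+\lambda\rho)$, where $\lambda=0$ at interior points. By (\ref{lef.prop}.1), applied with $\epsilon/(1+\lambda)$, this index is at most $d$. Therefore
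$$
H^i_c\bigl(N_b\cap\{h>a'\},\cL\bigr)=0\quad\mbox{for } i>d .
$$
As $\epsilon\downarrow0$ and $a'\downarrow a$, these open subsets of $N_b$ increase to $N_b\setminus W_a$. Thus $H^i(W_b,W_a;\cF)=0$ for $i>d$.

Since $u$ is an immersion on $\tilde S$ and on $\tilde T$, the set $N\cap W_0$ embeds locally into both $S$ and $T$. So its real dimension is at most $d$, and $H^i(W_0,\Delta;\cF)=0$ for $i>d$. It follows that the groups $H^i(W_b,\Delta;\cF)$ vanish for $i>d$ and form a surjective inverse system for $i=d$. Letting $b\to\infty$ completes the proof.
\end{proof}

Call a weakly constructible complex $C$ {\it tame} if
$$
R\Gamma(\tilde Y,C)\otimes A\to R\Gamma(\tilde Y,C\otimes A)
$$
is an isomorphism for every module $A$. If $f:X\to Y$ is projective and $\tilde X$ is homotopically finite, then $Rf_*\cL$ is tame for every local system $\cL$ on $X$, of any rank. For $C\neq0$ set
$$
\mu(C):=\max_i\bigl(i+\dim\operatorname{Supp}\cH^i(C)\bigr).
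$$

\begin{cor}\label{lef.cor}
Let $Y$ have a pluriminimal map and let $C\neq0$ be tame. Let $S$ be a stratum of a good stratification adapted to $C$, and $A$ a local system on $S$. Then
$$
H^i_c(S,C^\sharp\otimes A)\to H^i_c(S,C\otimes A)
$$
is surjective for $i=\mu(C)+\dim S$, and both sides vanish for larger $i$.
\end{cor}

\begin{proof}
Let $G$ be the extension of $A$ by zero and $\cF:=p_1^*C\otimes p_2^*G$. Using conical neighborhoods of $y$, we see that the stalk of $Rp_{2*}\cF$ at $y$ is $R\Gamma(\tilde Y,C\otimes G_y)$. So $Rp_{2*}\cF=C^\sharp\otimes G$ by tameness, and our map is $H^i(W,\cF)\to H^i(\Delta,\cF)$. The target vanishes for $i>e:=\mu(C)+\dim S$ for dimension reasons. Now apply Proposition \ref{lef.prop}.
\end{proof}

\begin{say}[Proof of Theorem \ref{int.thm}]\label{int.pf}
We use only that $Y$ is aspherical and has a pluriminimal map. Let $\cL$ be a local system of abelian groups on $X$, let $K:=Rf_*\cL$, and let $C$ be the cone of $K^\sharp\to K$. Since $\tilde Y$ is contractible, $K^\sharp$ is tame. So $C$ is tame and $C^\sharp=0$.

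Suppose that $C\neq0$. Choose a good stratum $S$, of dimension $s$, on which $V:=\cH^{\mu(C)-s}(C)$ is nonzero, and let $A:=\Hom(V,\Q/\Z)$. Then
$$
H_c^{\mu(C)+s}(S,C\otimes A)=H^{2s}_c(S,V\otimes_\Z A)
$$
is the group of coinvariants of $V\otimes_\Z A$. It is nonzero, as the pairing to $\Q/\Z$ shows. This contradicts Corollary \ref{lef.cor}.

Thus $K^\sharp\cong K$. So the $R^if_*\cL$ are locally constant and $H^*(\tilde X,\cL)\cong H^*(X_y,\cL)$ for every $y$. Every local system on $\tilde X$ is a direct summand of the pull-back of its direct image on $X$. Hence $X_y\into\tilde X$ is acyclic. If there are no perfect normal subgroups, these inclusions are homotopy equivalences. Then so is $X_{y'}\into f^{-1}(U)$ for $y'\in U$, whenever $U$ is a small neighborhood of $y$ such that $f^{-1}(U)$ deformation retracts to $X_y$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{str.thm}]
If (\ref{str.thm}.2) holds, then $\tilde X$ is simply connected and has the homology of a fiber. So it is homotopically finite.

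Conversely, assume (\ref{str.thm}.1). By \cite{Eys04}, the universal cover $\tilde X$ is holomorphically convex, and the quotient $Y$ of its Remmert reduction by $\pi_1(X)$ is a normal projective variety. The action is free, as there is no torsion. Thus $f:X\to Y$ satisfies the assumptions of Lemma \ref{pm.lem}. By (\ref{int.pf}), it is enough to show that $Y$ is smooth and aspherical. Set $n:=\dim Y$ and $k:=\dim X-n$.

Fix a field $\kappa$. Let $K:=Rf_*\kappa$, and let $m$ be the top degree in which $H^*(\tilde X,\kappa)$ is nonzero. A compact subvariety of $\tilde X$ has a nonzero rational homology class, so $2\dim X_y\leq m$ for all $y$. In particular $\cH^i(K)=0$ for $i>m$.

Let $S$ be the open stratum of a good stratification adapted to $K$, with $f$ smooth over $S$. If $A$ is the dual of $\cH^m(K^\sharp)$, then $H_c^{2n+m}(S,K^\sharp\otimes A)\neq0$. Corollary \ref{lef.cor} gives $\mu(K)\geq m+n$. Therefore $\cH^m(K)$ has full support. It follows that $m=2k$, that $\mu(K)=2k+n$, and that all fibers have dimension $k$. The surjectivity in Corollary \ref{lef.cor}, with $A=\kappa$, now shows that
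$$
H^{2k}(\tilde X,\kappa)\to H^{2k}(X_y,\kappa)=\kappa\quad\mbox{is onto for general }y.
\eqno{(\ref{str.thm}.3)}
$$

Next we claim that $b_{2k}(\tilde X)=1$; compare \cite{Got}. The group $H^*_c(\tilde X,\Q)=H^*(X,\Q\Gamma)$ is the cohomology of $\Gamma$ with values in $C^*(\tilde X,\Q)\otimes\Q\Gamma$. The diagonal action on this complex is isomorphic to the action on the second factor alone. Hence
$$
H^*_c(\tilde X,\Q)\cong H^*(\tilde X,\Q)\otimes H^*(\Gamma,\Q\Gamma).
$$
By Poincar\'e duality, the last factor is 1-dimensional and the Betti numbers of $\tilde X$ are symmetric. So $b_{2k}=b_0=1$. Since $\kappa$ was arbitrary, $H_{2k}(\tilde X,\Z)\cong\Z$, and by (\ref{str.thm}.3) a general fiber is a generator.

Let $F_j$ be the irreducible components of any fiber $X_y$. A small $n$-dimensional disc transversal to $F_j$ at a general point is finite, of some degree $m_j\geq1$, over a neighborhood of $y$. Nearby general fibers are homologous to $\sum m_j[F_j]$. Each $[F_j]$ is a positive multiple of the generator, since it has positive volume. So there is one component and $m_1=1$. As $Y$ is normal, the disc maps isomorphically. Thus $Y$ is smooth.

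Finally, choose $\alpha\in H^{2k}(\tilde X,\kappa)$ of degree 1 on the general fiber. For $\beta\in H^j(\tilde Y,\kappa)$ with $j>0$ we get $\beta=f_*(\alpha\cup f^*\beta)=0$, because $H^{2k+j}(\tilde X,\kappa)=0$. This holds for all fields and $\tilde Y$ is simply connected, so $\tilde Y$ is contractible. \qed
\end{say}

\subsection*{Variations of Hodge structure}{\ }

For an arbitrary aspherical variety we do not know how to find a pluriminimal map. We use instead that the ample classes come from $\Gamma$.

\begin{prop}\label{vhs.prop}
Let $Y$ be a projective variety with a very ample line bundle $L$ such that $c_1(L)$ is in the image of $H^2(\Gamma,\R)$. Let $U\subset Y$ be a smooth, locally closed subvariety of dimension $d$. Let $V\neq0$ be a polarized complex variation of Hodge structure on $U$ with quasi-unipotent monodromy at infinity. Then there is a unitary representation of $\Gamma$ on a Hilbert space $\HH$ such that
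$$
H^d_c(U,V\otimes\HH)\to H^d(U,V\otimes\HH)\quad\mbox{is nonzero.}
$$
\end{prop}

\begin{proof}
We may assume that $d>0$ and shrink $U$ to be affine. Choose a smooth projective compactification $Z$, mapping to $Y$, with simple normal crossing boundary $D$. Let $\omega$ be the curvature form of the Fubini--Study metric of $L$. It is K\"ahler on $U$ and exact on $\tilde Z$. Let $E\subset V\otimes\cO_U$ be the smallest nonzero piece of the Hodge filtration. Its Hodge metric is Nakano semipositive \cite[\S7]{Sch}. We will construct a nonzero $L^2$ holomorphic $d$-form with values in $E\otimes\HH$.

We use the following standard consequence of \cite[Thm.5.1]{Dem}.

\smallskip
(\ref{vhs.prop}.1) Let $F$ be a Hermitian holomorphic bundle on a $d$-fold that admits a complete K\"ahler metric. Let $\psi$ be quasi-plurisubharmonic and bounded above, such that $i\Theta_F+\ddb\psi$ dominates a K\"ahler form in the sense of Nakano. If $\psi$ is smooth on a punctured neighborhood of $x$ and $\psi\leq d\log|z-x|^2+O(1)$ there, then some $L^2$ holomorphic $F$-valued $d$-form is nonzero at $x$.

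\smallskip
{\it Step 1: Behavior along $D$.} Take a chart where $D=(z_1\cdots z_r=0)$. Make the monodromies $\exp N_j$ unipotent by extracting roots $w_j$ of $z_1,\dots,z_r$, and set $w_j:=z_j$ for $j>r$. From a multivalued flat frame $v_k$ we get the single valued holomorphic frame
$$
e_k=\exp\bigl(-\textstyle\sum_j\frac{\log w_j}{2\pi i}N_j\bigr)v_k .
$$
The Hodge norms of the $e_k$ and of the dual frame $e_k^*$ are bounded by a power of $\prod_{j\leq r}\bigl|\log|w_j|\bigr|$; see \cite{CKS}. Since $E^*$ is seminegative, $\log\bigl|e_k^*|_E\bigr|$ is plurisubharmonic. After adding $\epsilon\log|w_1\cdots w_r|$ it tends to $-\infty$ along $D$. By the maximum principle, letting $\epsilon\to0$, it is locally bounded above.

Let $\sigma=\sum h_ke_k\,dw_1\wedge\cdots\wedge dw_d$ be an $L^2$ holomorphic form with values in $E$ tensored with a Hilbert space. By the above, the $h_k$ are square integrable. Hence

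\smallskip
(\ref{vhs.prop}.2) the $h_k$ extend holomorphically across $D$, and on a smaller chart they are bounded by a fixed multiple of $\|\sigma\|_{L^2}$.

\smallskip
{\it Step 2: Singular weights.} Let $A_0$ be very ample on $Z$ and $A:=K_Z\otimes A_0^{d+1}$. The Hilbert space $\mathcal B$ of $L^2$ holomorphic sections of $A$ on $\tilde Z$ has no base points. Indeed, apply (\ref{vhs.prop}.1) to $d\log\sum|g_j|^2$, where the $g_j$ span the sections of $A_0$ vanishing at a given point of $Z$. So, for an orthonormal basis $s_j$ of $\mathcal B$, the $\Gamma$-invariant function $\sum|s_j|^2$ lies between two positive constants.

Since $L$ is big on $Z$, we can write $L^m=A(G)$, where $G=(s_G=0)$ is effective. Fix $x\in\tilde U$ not lying over $G$. The sections vanishing to order $\geq l$ at $x$ form a closed subspace $\mathcal B_l\subset\mathcal B$ of finite codimension. Each $L^2$ holomorphic section tends to 0 at infinity, so the base locus of $\mathcal B_l$ is compact. Its positive dimensional components miss $\tilde U$, because $\omega$ is exact. Summing over an orthonormal basis of $\mathcal B_l$, set
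$$
\psi_l:=\tfrac1m\log\textstyle\sum|s_Gs_j|^2 .
$$
Then $\psi_l$ is bounded above and $\omega+\ddb\psi_l\geq0$. On a punctured neighborhood of $x$ it is smooth and at most $\frac lm\log|z-x|^2+O(1)$.

\smallskip
{\it Step 3: Real powers of $L$.} Take a finite cover $\{Z_j\}$ of $Z$ with contractible intersections that trivializes $\tilde Z$ and $L$. Let $\gamma_{jk}\in\Gamma$ and $e^{a_{jk}}$ be the transition functions, and $e^{-\varphi_j}$ the metric. By the assumption on $c_1(L)$, after adding imaginary constants to the $a_{jk}$ we have
$$
a_{jk}+a_{kl}-a_{jl}=i\,c(\gamma_{jk},\gamma_{kl})
$$
for a normalized real 2-cocycle $c$ of $\Gamma$. Shrinking the cover, we may assume that the $a_{jk}$ and $\varphi_j$ are bounded.

For $t>0$ define unitary operators on $\ell^2\Gamma$ by $\lambda_t(\gamma)\delta_g:=e^{-itc(\gamma,g)}\delta_{\gamma g}$. Then
$$
\lambda_t(\gamma)\lambda_t(\gamma')=e^{-itc(\gamma,\gamma')}\lambda_t(\gamma\gamma'),
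\eqno{(\ref{vhs.prop}.3)}
$$
so the monomial matrices $e^{ta_{jk}}\lambda_t(\gamma_{jk})$ form a cocycle. It defines a line bundle $L_t$ on $\tilde Z$ with metric $e^{-t\varphi_j}$ and curvature $t\omega$.

Apply (\ref{vhs.prop}.1) on $\tilde U$ to $E\otimes L_t$ and $\frac t2\psi_l$, where $l\geq2md/t$. We obtain holomorphic $d$-forms $\sigma^t_j$ on $U\cap Z_j$, with values in $E\otimes\ell^2\Gamma$, such that
$$
\sigma_j^t=e^{ta_{jk}}\lambda_t(\gamma_{jk})\sigma_k^t .
$$
We scale them so that the $e^{-t\varphi_j}|\sigma_j^t|^2$ glue to a probability measure on $U$.

Now let $t\to0$ along a sequence, and let $\HH$ be the Hilbert space ultrapower of $\ell^2\Gamma$ for a nonprincipal ultrafilter. By (\ref{vhs.prop}.3), the $\lambda_t$ induce a unitary representation of $\Gamma$ on $\HH$. By the Cauchy estimates, the pointwise ultralimits of the $\sigma^t_j$ are holomorphic, and their norms converge locally uniformly along the ultrafilter. The limits glue to an $L^2$ holomorphic $d$-form $\sigma$ on $U$ with values in $E\otimes\HH$. By (\ref{vhs.prop}.2), a fixed compact subset of $U$ carries at least half of the mass for all $t\leq1$. Hence $\sigma\neq0$.

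\smallskip
{\it Step 4: The class of $\sigma$.} Near $D$ we use flat frames and the coordinates $\log z_1,\dots,\log z_r,z_{r+1},\dots,z_d$. Call a smooth form with values in $V\otimes\HH$ {\it decaying} if, near each point of $D$, there is an $\epsilon>0$ such that its coefficients and each of their derivatives are $O(|z_1\cdots z_r|^\epsilon)$ on sectors. By (\ref{vhs.prop}.2), the closed form $\sigma$ is decaying.

Decaying forms make up a complex of fine sheaves on $Z$. Its stalks along $D$ are acyclic. Indeed, if $\xi$ generates the flow $\Phi_s:z_1\mapsto e^sz_1$, then $\eta\mapsto\int_{-\infty}^0\Phi_s^*(\iota_\xi\eta)\,ds$ is a contracting homotopy. So the subcomplex of forms vanishing near $D$ has the same cohomology. Thus $\sigma=\tau+d\beta$, where $\tau$ is closed with compact support in $U$ and $\beta$ is decaying.

Let $Q$ be the flat Hermitian pairing on $V\otimes\HH$ given by the polarization; it is definite on $E\otimes\HH$. There are no boundary terms in Stokes' theorem for decaying forms, so
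$$
\int_UQ(\tau\wedge\bar\sigma)=\int_UQ(\sigma\wedge\bar\sigma)\neq0 .
$$
Therefore $\sigma$ is not exact on $U$. Its class is the image of $[\tau]\in H^d_c(U,V\otimes\HH)$.
\end{proof}

\begin{cor}\label{vhs.cor}
Let $Y$ be an aspherical projective variety and $P$ a constructible complex of $\C$-vector spaces. Assume that, on some open subset $U$ of its support, $P$ is a shift of a variation $V$ as in Proposition \ref{vhs.prop}. Then $H^*(\tilde Y,P)\neq0$.
\end{cor}

\begin{proof}
A triangulation gives a bounded complex $M$ of finitely generated free $\C\Gamma$-modules such that $R\Gamma(Y,P\otimes A)=M\otimes_{\C\Gamma}A$ for every $\Gamma$-module $A$; see \cite[8.1.11]{KS}. Taking for $A$ all functions on $\Gamma$, we see that $R\Gamma(\tilde Y,P)$ is the $\C$-linear dual of $\Hom_{\C\Gamma}(M,\C\Gamma)$. If it is zero, then $M$ is contractible, hence $H^*(Y,P\otimes\HH)=0$. But the map in Proposition \ref{vhs.prop} factors through this group.
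\end{proof}

\begin{say}[Proof of Theorem \ref{rat.thm}]
If $f$ is a $\Q$-homology fiber bundle, then $\tilde X$ has the rational cohomology of a fiber. Conversely, assume that $H^*(\tilde X,\C)$ is finite dimensional. Set $K:=Rf_*\C$, $n:=\dim Y$ and $k:=\dim X-n$.

Let $P$ be a direct summand of $K$. The cone of $P^\sharp\to P$ is constructible and has no cohomology on $\tilde Y$. By the preceding proof, with $A=\C\Gamma$, it has no compactly supported cohomology either. So the cup product is an isomorphism
$$
H^*(\tilde Y,P)\otimes H_c^*(\tilde Y,\C)\cong H^*_c(\tilde Y,P).
$$
For $P=K$, Poincar\'e duality on $\tilde X$ shows that $H^*_c(\tilde Y,\C)$ is 1-dimensional. Thus $\tilde Y$ is irreducible, and the generator, of degree $2n$, can be supported in any small ball in its smooth locus. A class that vanishes on this ball has zero product with the generator. Hence
$$
H^*(\tilde Y,P)\to\cH^*(P)_y\quad\mbox{is injective for every smooth point }y\in\tilde Y.
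\eqno{(\ref{rat.thm}.1)}
$$

By the decomposition theorem \cite{BBD,Sai} and \cite[1.13]{Del}, $K$ is a direct sum of shifted intersection complexes $IC(V)$, where each $V$ is an irreducible local system as in Proposition \ref{vhs.prop}. Each summand has nonzero cohomology on $\tilde Y$ by Corollary \ref{vhs.cor}. By (\ref{rat.thm}.1), $V$ is therefore defined on an open subset $U\subset Y$ and has a nonzero flat section on $\tilde U$. Being irreducible, $V$ is trivial on the Galois cover $\tilde U$, so it extends to a local system on $Y$. With $I:=IC_Y[-n]$ we get
$$
K\cong\textstyle\bigoplus_{j=0}^{2k}I\otimes V^j[-j],
$$
where the $V^j$ are local systems on $Y$, the constant one is a summand of $V^0$, and $V^{2k}\neq0$.

By (\ref{rat.thm}.1), $H^j(\tilde X,\C)=0$ for $j>2k$. So no fiber has dimension $>k$, and $\cH^j(K)=0$ for $j>2k$. This forces $\cH^i(I)=0$ for $i>0$. Thus $I=\nu_*\C$, where $\nu$ is the normalization of $Y$. Again by (\ref{rat.thm}.1), $H^*(\tilde Y,I)=\C$, so $I/\C_Y$ has no cohomology on $\tilde Y$. Generically on its support this sheaf has finite monodromy, so it is zero by Corollary \ref{vhs.cor}. Hence $R^jf_*\C=V^j$ is locally constant. \qed
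\end{say}

\subsection*{Families of abelian surfaces}{\ }

The general fibers in Theorem \ref{ex.thm} come from threefolds over $\p^1$ with multiple fibers of multiplicities $2,3,5$. We move the double fiber and let it collide with the other two. The difficulty is that it must also cross the singular fibers without creating new singularities. This dictates the choice of the pencil.

\begin{say}[A pencil of Jacobians]\label{pencil.say}
Consider the genus 2 curves
$$
C_t:\quad y^2=x(x-1)(x-4)(x^2-t^4),
$$
and let $\Sigma$ be the set of 8 points where $t^4\in\{1,16\}$. Around $c\in\Sigma$ the monodromy $T_c$ is the square of a Dehn twist along a nonseparating cycle $\delta_c$. Around $t=0$ three branch points rotate by $4\pi$, which gives a Dehn twist along a separating curve. The same holds at $t=\infty$, after substituting $(t^2x,t^5y)$ for $(x,y)$. So $H:=H_1(C_t,\Z)$ extends to a local system on $\p^1\setminus\Sigma$, and the Jacobians $J_t=H_\R/H$ extend to a smooth family there.

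The invariants of $H_\Q$ have the dimension of $H^1$ of a smooth projective model of the total space. This is zero, since the projection to the $x$-line is a genus 1 fibration with monodromy $-1$ around $x=1$. Therefore the $\delta_c$ span $H_\Q$.

Identify $H/2H$ with the even sets of branch points modulo complements. The class $\nu=\{t^2,-t^2\}$ is invariant and $\langle\nu,\delta_c\rangle$ is odd for every $c$. Set $A_t:=J_t/\langle\nu/2\rangle$.

Near $c$ choose a symplectic basis with $a_1=\delta_c$ and $b_1\equiv\nu$ modulo 2. The period matrix is holomorphic at $c$, except for a summand $\frac1{\pi i}\log(t-c)$ in its first entry. Thus
$$
J_t=(\C^*)^2/\langle\gamma^2,\beta\rangle,\qquad A_t=(\C^*)^2/\langle\gamma,\beta\rangle,
$$
where $\gamma=\bigl((t-c)\gamma_1,\gamma_2\bigr)$ and $\beta=(\beta_1,\beta_2)$, the $\gamma_j,\beta_j$ are holomorphic units, and $|\beta_2|<1$. Let the first factor $\C^*$ degenerate to an infinite chain of rational curves, which $\gamma$ shifts by one step. The quotients are Mumford's degenerations \cite{Mum}. They complete our families to smooth algebraic threefolds with an \'etale double cover $J\to A$.

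The fiber $A_c$ is a ruled surface $\p(\cO\oplus\xi)$ over an elliptic curve, with $\deg\xi=0$, glued along two disjoint sections. Along the double curve, $t-c=x_1x_2$ in local coordinates. The key property is that $J_c$ has two smooth components, interchanged by the deck transformation.
\end{say}

\begin{say}[Logarithmic transforms]\label{log.say}
Choose distinct points $p_2,p_3,p_5\in\C\setminus\Sigma$ and vectors $w_m\in\frac1mH\setminus H$, with $w_2=\nu/2$. To standard loops around the $c\in\Sigma$ and the $p_m$ assign the affine maps
$$
x\mapsto T_cx+k_c\delta_c\quad(k_c\in\Q),\qquad x\mapsto x+w_m .
$$
Their product is the translation by $\sum k_c\delta'_c+\sum w_m$, where the $\delta'_c$ are obtained from the $\delta_c$ by a unitriangular substitution. Choose the $k_c$ to make it zero. We get twisted forms of $J\to A$ over the complement of these 11 points.

At $c\in\Sigma$ the affine map has a rational fixed point, so the twist is locally trivial and we fill in $J_c\to A_c$. At $p_m$ we take the base change $s^m=t-p_m$ and divide by $\mu_m$, acting by rotation of $s$ and translation by $w_m$. This produces compact complex manifolds
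$$
T'\to T\stackrel{g}{\longrightarrow}\p^1 .
$$
All fibers of $g$ are irreducible, and the only multiple ones lie over $p_3$ and $p_5$. Since $w_2$ acts trivially on $A$, the double cover $T'\to T$ is branched exactly along the smooth fiber over $p_2$. Hence
$$
g^*\cO(1)\cong M^2,
$$
where $M$ defines the double cover $J_t\to A_t$ for every $t\notin\{p_2,p_3,p_5\}$.

We check that $T$ is projective. Multiplication by a sufficiently divisible integer gives a generically finite meromorphic map $T\dashrightarrow A$. So $T$ has an effective divisor, without vertical components, whose square is positive on the fibers. On an abelian surface and on $\p(\cO\oplus\xi)$, an effective divisor with positive square is ample. So our divisor is $g$-ample.
\end{say}

\begin{say}[The fourfold]
Let $\ell_c$ be a linear form vanishing at $c\in\Sigma$. The equations $\eta_c^2=\ell_c$ define a smooth curve $Y\subset\p^7$ of genus 129. It is a $(\Z/2)^7$-cover $\pi:Y\to\p^1$, branched over $\Sigma$, and $\pi^*\cO(1)=\cO_Y(2)$. Using $M\boxtimes\cO_Y(1)$, form the double cover
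$$
X':=\bigl(w^2=g(x)-\pi(y)\bigr)\longrightarrow T\times Y .
$$
It is singular only over the double curves of the $A_c$, at the zeros of $\eta_c$. There its equation is
$$
x_1x_2=ab,\quad\mbox{where } a=w-i\eta_c,\ b=w+i\eta_c .
$$
Over $A_c\times Y$ the equation is $w^2=-\eta_c^2$, so the preimage of $A_c\times Y$ is the image of $J_c\times Y$. A component of $J_c$ thus gives a Weil divisor $G_c\subset X'$. By the key property in (\ref{pencil.say}), near a singular point we may write
$$
G_c=(x_1=a=0)\cup(x_2=b=0).
$$
Its ideal is $(x_1,a)(x_2,b)$. The two factors have the same blow-up, since $x_1/a=b/x_2$. So blowing up all the $G_c$ gives a projective small resolution $X\to X'$.

Let $f:X\to Y$ be the projection. In the chart $x_1=\lambda a$, $b=\lambda x_2$ we have $2i\eta_c=\lambda x_2-a$, and the other chart is similar. So $f$ is smooth along the exceptional set. The only singular fibers of $f$ are those with $\pi(y)=p_m$ for $m=3,5$. The critical locus in such a fiber is the abelian surface $Z=(s=w=0)$, and locally
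$$
f=s^m-w^2 .
$$
\end{say}

\begin{say}[Proof of Theorem \ref{ex.thm}]
Recall that, for a projective manifold fibered over a curve with connected fibers, the quotient of $\pi_1$ by the image of $\pi_1$ of a general fiber is the orbifold fundamental group of the base \cite[Lem.4.2]{CKO}.

For general $y$, the map $X_y\to\p^1$ has general fiber $J_t$ and multiple fibers of multiplicities $2,3,5$. So $\pi_1(X_y)$ maps onto $A_5$.

Let $X_0$ be a singular fiber. Its normalization, locally given by $s=v^2$, $w=v^m$, is smooth and homeomorphic to $X_0$. It has exactly two multiple fibers over $\p^1$, of coprime multiplicities $2m$ and $15/m$. Hence $H=\pi_1(J_t)\to\pi_1(X_0)$ is onto. The $\delta_c$ are in the kernel, so $\pi_1(X_0)$ is finite abelian.

The coordinates $(s,w)$ along $Z$ are unique up to $\mu_m\times\mu_2\cong\mu_{2m}$, which gives a character $\chi:\pi_1(Z)\to\mu_{2m}$. It is the monodromy of $v$. Since $v^{2m}=t-p_m$, the corresponding cover of $Z$ is a nearby fiber $J_t$, which is connected. So $\chi$ is onto, with kernel $\pi_1(J_t)$. Consequently there is a loop $\lambda\in\pi_1(Z)$ that is trivial in $X_0$ and such that $\chi(\lambda)$ generates $\mu_{2m}$.

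Let $\cL$ be any local system on $\tilde X$. Its vanishing cycles along $Z$ are, up to shift, $\Phi\otimes\cL|_Z$, where the stalk of $\Phi$ is $H^1$ of the Milnor fiber of $s^m-w^2$. The loop $\lambda$ acts trivially on $\cL$. On $\Phi$ its characteristic polynomial is $(z^m+1)/(z+1)$, whose value at $z=1$ is 1. So $\lambda-1$ is invertible on $\Phi\otimes\cL|_Z$. But $Z$ is a torus, so $\lambda-1$ acts as zero on the cohomology. Hence $H^*(Z,\Phi\otimes\cL)=0$.

It follows that the direct images of $\cL$ are locally constant on the disc $\tilde Y$, so every $X_y\into\tilde X$ is acyclic. Since $\pi_1(X_0)$ is abelian, $X_0\into\tilde X$ is a homotopy equivalence. Thus $\tilde X$ is homotopically finite, which already answers (\ref{main.ques}.2).

Finally, $\pi_1(X)$ is an extension of $\pi_1(Y)$ by the finite abelian group $\pi_1(X_0)$. Over a finite \'etale cover of $Y$ the extension becomes central, and over a further one it splits. Replace $Y$ by this cover and $X$ by the finite \'etale cover given by the splitting. Then $\pi_1(X)\cong\pi_1(Y)$, the space $\tilde X$ is still homotopically finite, and the singular fibers are simply connected. The new fundamental group of a general fiber is normal in the old one with abelian quotient, so it still maps onto $A_5$. \qed
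\end{say}

\end{document}
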